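\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Diameter control in families]{Diameter and curvature control in families of mean convex flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, diameter and curvature control at the first singular time of a mean convex mean curvature flow can fail only on a set of initial data of infinite codimension. Namely, after an arbitrarily small perturbation of any finite-dimensional family of mean convex hypersurfaces, every flow in the family has isolated singularities at its first singular time, bounded intrinsic diameter, and second fundamental form bounded in $L^q$ for some $q>1$. The singularities may be degenerate, and their axes may have any dimension. The proof attaches to each such singularity a formal power series whose gradient governs the curvature of all nearby flows.
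\end{abstract}

\maketitle

\section{Introduction}

Let $M_0\subset\R^{n+1}$, $n\geq2$, be a smooth closed embedded hypersurface, and let $M_t$ be its evolution by mean curvature flow. The evolution is smooth until a first singular time $T<\infty$, at which the second fundamental form $A$ becomes unbounded. Gianniotis and Haslhofer \cite{GH} asked how much of the geometry survives.

\begin{question}[Diameter and curvature control]\label{q_control}
Does the intrinsic diameter of $M_t$ stay bounded as $t\nearrow T$? For which $q$ does $\int_{M_t}|A|^q\,d\mu$ stay bounded?
\end{question}

For two-convex flows they bounded the diameter and reached the sharp exponent $q=n-1$, improving on Head \cite{Head} and Cheeger-Haslhofer-Naber \cite{CHN}. Du \cite{Du} treated flows with neck and conical singularities, and Huang-Jiang \cite{HJ} treated all embedded surfaces in $\R^3$. In each of these settings the cylindrical singularities have a one-dimensional axis, and the task is to bound the length of tubes.

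A general mean convex flow has singularities modelled on $\R^k\times S^{n-k}$ for any $k\leq n-1$. Its regions of high curvature can then be thin $k$-dimensional sheets of complicated shape. No exponent $q>1$ works for all such flows, since a thin $S^{n-1}\times S^1$ can collapse onto a sphere of dimension $n-1$. In particular, for $n\geq3$ the diameter cannot be bounded through Topping's inequality \cite{Top}. A closely related problem is the conjecture of Colding-Minicozzi \cite{CM_sing} that the singular set has finitely many components. Finiteness of the singular times was recently proved for mean convex surfaces in $\R^3$ \cite{S26}. On the other hand, in smooth ambient metrics the first singular set can be an arbitrary closed subset of the axis \cite{Tsi}.

In higher dimensions the best understood case is that of generic initial data. Nondegenerate cylindrical singularities are isolated, by work of Sun-Xue \cite{SX} and Sun-Wang-Xue \cite{SWX}. Sz\'ekelyhidi \cite{Sz1,Sz2} showed that they are generic at the first singular time, and Daniels-Holgate-Hershkovits-Sz\'ekelyhidi \cite{DHS} showed that they are generic at all times. The latter authors raise the following question.

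\begin{question}[Families]\label{q_families}
What can be said about a generic $p$-parameter family of mean curvature flows?
\end{question}

Degenerate singularities appear already in paths of initial data \cite{AAG,AV}. So in a family one has to control them rather than remove them. Our main theorem does this at the first singular time, for every $n$ and every $p$. We write $\diam(M_t)$ for the sum of the intrinsic diameters of the components of $M_t$.

\begin{theorem}[Diameter and curvature control in families]\label{thm_main}
Let $\{M^b\}_{b\in B}$ be a smooth family of mean convex hypersurfaces in $\R^{n+1}$, parametrized by a compact manifold $B$ of dimension $p$. After an arbitrarily $C^\infty$-small perturbation of the family, the following holds for \emph{every} $b\in B$.

Let $M_t$ be the level set flow of $M^b$ and let $T$ be its first singular time. There are $\delta>0$, $\theta<1$ and $C<\infty$ such that up to time $T+\delta$ the flow has only finitely many singular points, all at time $T$, and for $t\in[0,T+\delta]\setminus\{T\}$
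\begin{equation}
\diam(M_t)\leq C,\qquad \int_{M_t}|A|^q\,d\mu\leq C,\qquad \max_{M_t}|A|\leq\frac{C}{|T-t|^{\theta}}.
\end{equation}
Here $q=q(n,p)>1$.
\end{theorem}

Thus the initial data for which these conclusions fail have infinite codimension. The good perturbations are in fact prevalent in the sense of \cite{HSY}.

Theorem \ref{thm_main} combines two statements. Let $u$ be the arrival time of the flow, so that $M_t=\{u=t\}$ and $H=1/|\nabla u|$. Define the \emph{order} of a singular point $x_0$ by
\begin{equation}\label{def_order}
\ord(x_0)=\limsup_{\sigma\to0}\ \frac{\log\min_{|x-x_0|=\sigma}|\nabla u(x)|}{\log\sigma}\ \in[1,\infty].
\end{equation}
Finite order means that the curvature is bounded by a power of the inverse distance to $x_0$. Spherical singularities have order $1$, and non-isolated ones have infinite order. The first statement involves no genericity and is not restricted to the first singular time.

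\begin{theorem}[Finite order implies control]\label{thm_finite}
Suppose that all singular points of a mean convex flow at times $\leq t_*$ have order at most $m<\infty$. Then for some $\delta>0$ the flow has only finitely many singular points up to time $t_*+\delta$, and none after time $t_*$. Near each of them the arrival time satisfies a {\L}ojasiewicz inequality
\begin{equation}\label{loj}
|\nabla u|\geq c\,|u-u(x_0)|^{\theta},\qquad \theta<1.
\end{equation}
Moreover, $\diam(M_t)$ and $\int_{M_t}|A|^q\,d\mu$ are uniformly bounded over all regular times $t\leq t_*+\delta$, for every $q<1+\frac{n-1}{m}$.
\end{theorem}

Colding-Minicozzi \cite{CM_AT} proved \eqref{loj} when $u$ is $C^2$, which is a very restrictive condition \cite{CM_reg}.

\begin{theorem}[Finite order is typical]\label{thm_typical}
Any family as in Theorem \ref{thm_main} has arbitrarily $C^\infty$-small perturbations such that, for every $b\in B$, all singular points at the first singular time have order at most $2(p+n)^{n-1}+2$.
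\end{theorem}

Both theorems rest on the following description of an arbitrary singular point at the first singular time.

\begin{theorem}[Generating function]\label{thm_gen}
Let $M^\lambda$, $\lambda\in\R^D$, be a smooth family of mean convex hypersurfaces with arrival times $u_\lambda$. Let $x_0$ be a singular point of the flow of $M^0$ at its first singular time, with tangent flow $\R^k\times S^{n-k}$. Then, in suitably scaled orthogonal coordinates $x=(z,y)\in\R^k\times\R^{n+1-k}$ centered at $x_0$, there are formal power series $\gamma(z,\lambda)$ and $W(\zeta,\lambda)$, and a formal change of coordinates $\zeta=\zeta(z,\lambda)$, with the following property.

Let $P_K(x,\lambda)$ be the Taylor polynomial of degree $K$ of $(y-\gamma,\partial_\zeta W)$. For all $K\geq4$ and $\eps>0$ there is a $C<\infty$ such that
\begin{equation}\label{two_sided}
C^{-1}|P_K(x,\lambda)|^{1+\eps}\leq|\nabla u_\lambda(x)|\leq C|P_K(x,\lambda)|^{1-\eps}
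\end{equation}
at all sufficiently small $(x,\lambda)$ with $|P_K(x,\lambda)|\geq(|x|+|\lambda|)^{K/4}$.
\end{theorem}

In particular, at such a point the $\limsup$ in \eqref{def_order} is a limit, and it is rational or infinite. Earlier normal forms at cylindrical singularities, and their consequences for the singular set, can be found in \cite{SX,SWX2,Sz2}.

We point out what is not proved here. The constants $\delta,\theta,C$ in Theorem \ref{thm_main} depend on $b$. We do not decide Question \ref{q_control} for the exceptional flows. Finally, Theorem \ref{thm_typical} does not cover later singular times. Extending it would require, in particular, a version for degenerate singularities of the backwards uniqueness theorem of \cite{DHS}.

We now describe the ideas of the proof.

Imagine a flow close to $\R^k\times S^{n-k}$ in which the sphere over $z\in\R^k$ collapses at time $W(z)$. Then $M_t$ is a thin tube over $\{W>t\}$, the curvature along its rim is about $1/|\nabla W|$, and the singularities are the critical points of $W$. If $W$ were smooth, one could appeal to Tougeron's theorem \cite{Tou} that critical points are algebraically isolated outside a set of infinite codimension. But $u$ has no Taylor expansion at $x_0$, and this picture suffers from logarithmic corrections.

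We therefore define $W$ indirectly. We introduce $k$ auxiliary parameters $a$ that tilt the collapse time, and ask which tilt produces a singularity over a given $z$. This problem can be solved to all orders in $z$, and a first variation formula shows that the solution $a(z)$ is a gradient. The true flow is the one with $a=0$. It differs from the formal solution by an unstable mode of size $|P_K|$. We follow this mode down the scales, as in Simon's three annulus argument \cite{Sim}, and read off the curvature from the scale at which it becomes large.

The main difficulty is that none of this can be confined to the cylindrical region. At each scale there may be caps and further singularities, about which we know nothing, and whose influence must not disturb an expansion to all orders. We handle them by a maximum principle with weight $H^E$, where $E$ is arbitrarily large. It is modelled on the semi-local maximum principle of Bamler-Kleiner for Ricci flow \cite{BK}, and it uses the classification of ancient flows by Bamler-Lai \cite{BL}.

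Section \ref{sec_prelim} collects the known results that we need. Section \ref{sec_reduction} contains the weighted estimates, and Section \ref{sec_gen} the proof of Theorem \ref{thm_gen}. Theorems \ref{thm_finite} and \ref{thm_typical}, and with them Theorem \ref{thm_main}, are proved in Sections \ref{sec_finite} and \ref{sec_typical}.

\section{Notation and preliminaries}\label{sec_prelim}

\subsection{The arrival time}

We call $M_0$ \emph{mean convex} if it is the smooth boundary of a compact domain $\mathcal K$ and $H>0$. Its level set flow is given by $M_t=\{u=t\}$, where $u:\mathcal K\to[0,\infty)$ is the arrival time. We write $\rho=|\nabla u|$, $\nu=\nabla u/\rho$, and
\begin{equation}
\cE(u)=\Pi^{ij}(\nabla u)\,\partial_{ij}u+1,\qquad \Pi(p)=I-\frac{p\otimes p}{|p|^2}.
\end{equation}
A \emph{model} is the arrival time $U:\R^{n+1}\to\R$ of an ancient noncollapsed flow that sweeps out all of space. The basic examples are the shrinking cylinders
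\begin{equation}
U_k(z,y)=-\frac{|y|^2}{2(n-k)},\qquad (z,y)\in\R^k\times\R^{n+1-k},\quad 0\leq k\leq n-1.
\end{equation}
The next theorem summarizes the regularity theory of White \cite{W1,W2,W3} and Haslhofer-Kleiner \cite{HK}, together with results of Colding-Minicozzi \cite{CM_uniq,CM_diff}.

\begin{theorem}\label{thm_known}
Let $M_0$ be mean convex.
\begin{enumerate}
\item The arrival time is $C^{1,1}$, and its critical points are the singular points of the flow. Elsewhere $u$ is smooth, $H=1/\rho$, $\cE(u)=0$, and $|\nabla^ju|\leq C_j\rho^{2-j}$ for $j\geq2$. The constants are locally uniform in $M_0$, and $u$ depends continuously on $M_0$ in $C^1_{\rm loc}$.
\item Let $u_i$ be arrival times whose initial hypersurfaces converge smoothly to $M_0$. If $r_i\to0$ and $|\nabla u_i(x_i)|\leq Cr_i$, then a subsequence of $r_i^{-2}(u_i(x_i+r_i\,\cdot)-u_i(x_i))$ converges to a model, in $C^1_{\rm loc}$ and smoothly away from the critical points. The same compactness holds for translates of a model.
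\item A model has convex superlevel sets. Its critical points are its maximum points, and lie in a plane of dimension $n-1$. Its other level sets are smooth, connected and not flat. Its blowdown is a rotation of some $U_k$.
\item At a critical point $x_0$, the functions $r^{-2}(u(x_0+r\,\cdot)-u(x_0))$ converge as $r\to0$ to a rotation of some $U_k$.
\end{enumerate}
\end{theorem}

\subsection{Ancient solutions}

We need two finer properties of models.

\begin{theorem}[Bamler-Lai, Du-Zhu]\label{thm_models}
Let $U$ be a model.
\begin{enumerate}
\item If $t<\sup U$, then on $\{U\leq t\}$ the function $|\nabla U|$ is bounded away from zero and is not bounded above.
\item Suppose that $\nabla U(0)=0$, and that $s^{-2}U(s\,\cdot)-U_k=O(s^{-\beta})$ as $s\to\infty$, locally uniformly on $\{y\neq0\}$, for some $\beta>0$. Then $U-U_k$ is constant.
\end{enumerate}
\end{theorem}

Indeed, by \cite{BL} a model is a round sphere or cylinder, an ancient oval times a Euclidean factor, or a translator. All of these have bounded curvature up to any time before extinction. This gives the lower bound in (1), and the rest of (1) follows from the blowdown. In (2) the case $k=0$ is contained in the same classification. For $k\geq1$ the rescaled flow converges exponentially as time tends to $-\infty$, so its cylindrical matrix vanishes. By \cite{DZ} it is then a round cylinder or a bowl times $\R^{k-1}$, and the latter has no critical point.

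\subsection{Normalization}\label{sec_norm}

In Sections \ref{sec_reduction} and \ref{sec_gen} we fix a singular point $x_0$ at the first singular time $T$. After a rotation its tangent flow is $U_k$. For small $r>0$ we replace $u$ by $r^{-2}(u(x_0+r\,\cdot)-T)$. Thus $u\to U_k$ as $r\to0$, and $\rho\leq C|x|$. Set
\begin{equation}
M=\{u=-1\},\qquad \Omega_0=\{-1\leq u<0\}.
\end{equation}
Fix $s_0\in(0,1)$ with $|u|<\frac14$ on $B_{2s_0}$. A \emph{scale} is a number $s=2^{-j}s_0$ with $j\geq0$. Constants may depend on the flow, but they are independent of $r$ unless we say that $r$ is fixed.

The linearization of $\cE$ at $u$ is the parabolic operator
\begin{equation}
L\varphi=\Delta_{M_t}\varphi+2\langle\nabla^{M_t}\log H,\nabla\varphi\rangle-\partial_t\varphi,\qquad \partial_t=H\partial_\nu.
\end{equation}
Thus $L\varphi=0$ exactly if $H\varphi$ is a Jacobi field. For small $h\in C^\infty(M)$, let $u[h]$ be the arrival time of the flow that starts at time $-1$ from $\{x-hH\nu:x\in M\}$. It depends smoothly on $h$ on compact subsets of $\{-1<u<0\}$. Its first variation in the direction $h$ is the solution of $L\varphi=0$ with $\varphi|_M=h$.

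For $h\in C_c^\infty(\R^k)$, let $\hat h(z,t)$ be the bounded solution of the heat equation with $\hat h(\cdot,-1)=h$. For small $r$ we regard $h$ as a function on $M$, equal to $h(z)$ on a large cylindrical piece of $M$ and zero elsewhere. The corresponding solution of $L\varphi=0$ is bounded by $\max|h|$. As $r\to0$ it therefore converges to $\hat h(z,U_k(x))$, smoothly on compact subsets of $\{-1<U_k<0\}$. Any finite jet of $\hat h(\cdot,0)$ at $z=0$ can be prescribed, because the derivatives of a Gaussian are linearly independent.

\section{Reduction to the cylindrical region}\label{sec_reduction}

\subsection{Two kinds of differences}

We have to estimate solutions of the linearized equation, and also differences between a flow and an approximate flow. We treat the two cases together.

\begin{itemize}
\item[(L)] Here $v=u$, $\tau=0$ and $\Omega=\Omega_0$. The function $\varphi$ is smooth on $\Omega$, and $F=L\varphi$.
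\item[(N)] Here $r$ is fixed. The function $v$ on $\{u\geq-1\}$ equals $u$ near the critical set of $u$, and $|\nabla^j(v-u)|\leq C_j\tau\rho^{2-j}$ for $j\geq0$, with fixed $C_j$ and small $\tau$. We set $\Omega=\{-\frac12\leq v<0\}$, $F=-\cE(v)$ and $\varphi=v'-v$, where $v'=u[h](\cdot+\xi)+\mathrm{const}$ for some small $h$ and $\xi$.
\end{itemize}

In both cases $\rho=|\nabla u|$ is positive on $\Omega$. In case (N) the Hessian of $\varphi$ is uniformly bounded.

Let $Q_x=B(x,c\rho(x))\cap\{v\leq v(x)\}$, where $c$ is so small that $\rho$ is comparable to $\rho(x)$ on $Q_x$. Suppose in case (N) that $\tau$ and $\rho(x)^{-2}\operatorname{osc}_{Q_x}\varphi$ are small. By interpolation $|\nabla\varphi|\ll\rho$ on $Q_x$, so $v'$ is regular there, and
\begin{equation}
F=\Pi^{ij}(\nabla v)\partial_{ij}\varphi+\langle Y,\nabla\varphi\rangle,\qquad Y=\int_0^1D\Pi^{ij}(\nabla v+t\nabla\varphi)\,\partial_{ij}v'\,dt.
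\end{equation}
Since $\Pi$ is homogeneous of degree zero, $\langle Y,\nabla v\rangle=O(|\nabla\varphi|/\rho)$. So this is a uniformly parabolic linear equation along the level sets of $v$. After scaling by $\rho(x)$ its coefficients are smoothly bounded, and they approach those of $L$ as the two small quantities tend to zero.

In both cases the interior $W^{2,p}$ estimates thus apply, up to the top of $Q_x$. Bounds for $\varphi$ and $\rho^2F$ give scale invariant H\"older bounds, and limits of normalized functions $\varphi$ with vanishing error solve the linearized equation. We refer to this as the \emph{interior estimate}.

\subsection{Damping at points of high curvature}

The following proposition is our analogue of the semi-local maximum principle in \cite{BK}.

\begin{proposition}\label{prop_damp}
For all $E\geq1$ and $\eps>0$ there are $R<\infty$ and $\delta>0$ with the following property. Suppose that $\tau\leq\delta$, $x\in\Omega$, $\rho(x)\leq\delta$, and that for some $\bar\varphi\in\R$ and $\Lambda>0$
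\begin{equation}
|\varphi-\bar\varphi|+\delta^{-1}\rho^2|F|\leq\Lambda\Big(\frac{\rho(x)}{\rho}\Big)^E\quad\text{on }B(x,R\rho(x))\cap\{v\leq v(x)\}.
\end{equation}
Then $|\varphi(x)-\bar\varphi|\leq\eps\Lambda$.
\end{proposition}

\begin{proof}
Take counterexamples with $R_i\to\infty$ and $\delta_i\to0$. Translate, rescale and subtract constants so that $x_i=0$, $\rho(x_i)=1$, $u_i(0)=0$ and $\bar\varphi_i=0$. Along a subsequence, $u_i$ and $v_i$ converge to a model $U$. By Theorem \ref{thm_models}(1) we have $|\nabla U|\geq c>0$ on $U^-=\{U\leq0\}$. Moreover, $\varphi_i/\Lambda_i$ subconverges on $U^-$ to a function $\varphi$ with
\begin{equation}\label{limit_bound}
\varphi(0)\neq0,\qquad|\varphi|\leq|\nabla U|^{-E}.
\end{equation}
More precisely, one of the following holds.
\begin{enumerate}
\item[(i)] We are in case (L), or $\Lambda_i\to0$. By the interior estimate, $\varphi$ solves the linearized equation at $U$.
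\item[(ii)] We are in case (N) and $\Lambda_i\to\Lambda\in(0,\infty)$. By Theorem \ref{thm_known}(2), $U+\Lambda\varphi$ is the restriction of a model $U'$.
\item[(iii)] We are in case (N) and $\Lambda_i\to\infty$. By the Hessian bound, $\varphi$ is affine.
\end{enumerate}
The function $\varphi$ is bounded, and it cannot be constant since $|\nabla U|$ is unbounded on $U^-$. As $U^-$ contains a halfspace, this excludes (iii).

In the other two cases choose $p_j\in U^-$ with $|\varphi(p_j)|\to\sup|\varphi|$. By \eqref{limit_bound}, $|\nabla U(p_j)|$ is bounded above and below. Translate $p_j$ to the origin and pass to a further limit. We may thus assume that $|\varphi|$ attains its maximum over $U^-$ at the origin. It remains to show that $\varphi$ is constant. In case (i) this is the strong maximum principle, as the level sets of $U$ are connected.

In case (ii), let $p\in U^-$ be a point where $\varphi$ takes its extreme value $\varphi(0)$. We claim that $\nabla U'(p)$ is a positive multiple of $\nabla U(p)$. This is clear if $U(p)<0$, or if $p$ is a maximum of $\varphi$. If $U(p)=0$ and $p$ is a minimum, then the two gradients are parallel, and $U'\geq U'(p)$ on $\{U=0\}$. The same inequality then holds on the convex hull of $\{U=0\}$, which has interior points. So $p$ is not a maximum point of $U'$, and the claim follows from Theorem \ref{thm_known}(3).

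Hence the flows of $U$ and $U'-\Lambda\varphi(0)$ are smooth near $p$, ordered for $t\leq0$, and touch at $p$. By the strong maximum principle they coincide in a backward neighborhood of $p$. By connectedness of the level sets, $\varphi$ is constant on $U^-$.
\end{proof}

\begin{lemma}\label{lem_global}
Let $E\geq1$, $c_0>0$, $\hat\rho=\min(\rho,1)$ and $w=e^{-|x|}\hat\rho^{-E}$. If $\varphi$ is smooth on $\Omega_0$ and vanishes on $M\cap\{\rho<c_0\}$, then
\begin{equation}
\sup_{\Omega_0}\frac{|\varphi|}{w}\leq C(E,c_0)\Big(\sup_M\frac{|\varphi|}{w}+\sup_{\Omega_0}\frac{\hat\rho^2|L\varphi|}{w}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Normalize the bracket to be $1$. Extend $\varphi$ by zero to earlier times across $M\cap\{\rho<c_0\}$. The extension lies in the parabolic $W^{2,p}$ class there, which is all that the proof of Proposition \ref{prop_damp} uses. Take $R,\delta$ from that proposition for $\eps=\frac14$, and decrease $\delta$ so that $R\delta\ll\min(c_0,1)$.

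Fix $t<0$ and a large $N$. Let $x$ be a maximum point of $e^{-Nu}|\varphi|/w$ on $\{-1\leq u\leq t\}$. It suffices to bound $|\varphi(x)|/w(x)$. If $\rho(x)\leq\delta$ and $|\varphi(x)|\geq2\delta^{-1}w(x)$, then the proposition applies with $\bar\varphi=0$ and $\Lambda=3|\varphi(x)|$, a contradiction.

If $\rho(x)>\delta$, consider the backward parabolic cylinder of radius $c\delta$ at $x$, cut off at time $-1$. On it we have $|\varphi|\leq Ce^{N(u-u(x))}|\varphi(x)|$. The local $L^1$-$L^\infty$ estimate gives $|\varphi(x)|\leq CN^{-1}|\varphi(x)|+Cw(x)$, with $C$ independent of $N$. Now choose $N=2C$.
\end{proof}

Call a function on $\Omega_0$ \emph{tame} if, for some $E$, it satisfies $|\nabla^j\varphi|\leq C_j\rho^{-E-j}$ for all $j\geq0$. Here the constants may depend on $r$.

\begin{corollary}\label{cor_tame}
Let $h$ depend smoothly on finitely many parameters, with $h=0$ at the origin. Then all Taylor coefficients of $u[h]$ are tame. If $h$ is the general linear combination of finitely many fixed functions in $C_c^\infty(\R^k)$, then their bounds on $B_{s_0}$ are independent of $r$.
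\end{corollary}

\begin{proof}
Expanding $\cE(u[h])=0$, we see that the coefficient $u_\alpha$ solves $Lu_\alpha=S_\alpha$. Here $S_\alpha$ is a sum of products of derivatives of at least two coefficients of lower positive order, with factors bounded by powers of $\hat\rho^{-1}$. The values of $u_\alpha$ on $M$ are determined by the jets of $h$, and vanish away from the supports of these. Let $c_0$ be a lower bound for $\rho$ on the supports. In the second situation, $c_0$ and all $C^j$ norms of the initial values are independent of $r$.

Assume inductively that the $j$-th derivatives of the lower coefficients are $O(e^{-|x|/2}\hat\rho^{-E-j})$. Then Lemma \ref{lem_global} applies to $u_\alpha$, with a larger $E$. Schauder estimates on parabolic cylinders of radius $c\hat\rho$ bound its derivatives. Converting time derivatives into ambient derivatives costs powers of $\max(\rho,1)\leq C(1+|x|)$, which are absorbed by passing from $e^{-|x|}$ to $e^{-|x|/2}$. This closes the induction.
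\end{proof}

\subsection{Affine approximation}

For $E\geq1$ and a scale $s$, set
\begin{equation}
\|\varphi\|_s=\sup_{\Omega\cap B_s}|\varphi|\Big(\frac\rho s\Big)^E,\qquad[\varphi]_s=\inf_{\bar\varphi\in\R}\|\varphi-\bar\varphi\|_s.
\end{equation}
Note that $\|\varphi\|_{s/2}\leq2^E\|\varphi\|_s$. For small $r$ and $\tau$, the norm $\|1\|_s$ is comparable to $1$, and $[\ell]_s$ is comparable to $s|\nabla\ell|$ for affine functions $\ell$. Moreover, $[\ell]_{s/2}/[\ell]_s\to\frac12$ as $rs,\tau\to0$, uniformly among nonconstant $\ell$.

\begin{lemma}\label{lem_affine}
Let $E\geq1$, $\mu\in(0,1)\cup(1,2)$ and $\eps>0$. There are $\delta>0$ and $l\in\mathbb N$ with the following property. Suppose that $2^ls\leq s_0$, $rs\leq\delta$, $\tau\leq\delta$, and
\begin{equation}
[\varphi]_{2^js}+\delta^{-1}\|\rho^2F\|_{2^js}\leq2^{j\mu}\Lambda\qquad(0\leq j\leq l).
\end{equation}
In case (N), suppose also that $\Lambda\leq\delta s^2$. Then $\|\varphi-\ell\|_s\leq\eps\Lambda$ for an affine function $\ell$, which is constant if $\mu<1$.
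\end{lemma}

\begin{proof}
Take counterexamples with $\delta_i\to0$ and $l_i\to\infty$, and rescale them to $s=1$. The functions $u_i$ and $v_i$ converge to $U_k$. After subtracting a constant, $f_i=\varphi_i/\Lambda_i$ satisfies $\|f_i\|_{2^j}\leq C2^{j\mu}$ for $j\leq l_i$. By the interior estimate, $f_i$ subconverges locally uniformly on $\{y\neq0\}$ to a solution $f$ of the heat equation on the shrinking cylinder, with
\begin{equation}
|f|\leq C(1+|x|)^{\mu}(1+|x|)^E|y|^{-E}.
\end{equation}
Hence the normalized Gaussian $L^2$ norm of $f$ at time $t$ is $O(|t|^{\mu/2})$ as $t\to-\infty$.

Expand $f$ in products of Hermite polynomials of degree $i$ and spherical harmonics of degree $j$. Each coefficient is a constant multiple of $|t|^{d/2}$, where
\begin{equation}
d=i+\frac{j(j+n-k-1)}{n-k}.
\end{equation}
The only values $d<2$ are $0$ and $1$, and they correspond to the constant and the linear functions on $\R^{n+1}$. So $f$ is affine, and it is constant if $\mu<1$.

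By Proposition \ref{prop_damp}, $|f_i|\rho^E$ is as small as we like on the part of $\Omega\cap B_1$ where $\rho$ is small, once $i$ is large. Thus $\|f_i-f\|_1\to0$, a contradiction.
\end{proof}

Taking $\mu=\frac32$ and a smaller $\eps$, we obtain the following three annulus property.

\begin{corollary}\label{cor_three}
Let $E\geq1$ and $0<\eps<\frac14$. There are $\delta>0$ and $l\in\mathbb N$ with the following property. Suppose that $2^ls\leq s_0$, $rs\leq\delta$, $\tau\leq\delta$, $[\varphi]_s>0$, and
\begin{equation}\label{growth}
[\varphi]_{2^js}\leq2^{3j/2}[\varphi]_s,\qquad\|\rho^2F\|_{2^js}\leq\delta[\varphi]_s\qquad(0\leq j\leq l).
\end{equation}
In case (N), suppose also that $[\varphi]_s\leq\delta s^2$. Then $\|\varphi-\ell\|_s\leq\eps[\varphi]_s$ for an affine function $\ell$, and
\begin{equation}\label{ratio}
2^{-1-\eps}[\varphi]_s\leq[\varphi]_{s/2}\leq2^{-1+\eps}[\varphi]_s.
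\end{equation}
In particular, the first inequality in \eqref{growth} passes from $s$ to $s/2$.
\end{corollary}

\section{The generating function}\label{sec_gen}

\subsection{Unstable solutions}

Fix $h_1,\dots,h_k\in C_c^\infty(\R^k)$ with $\partial_{z_j}\hat h_i(0,0)=\delta_{ij}$. Let $\psi_i$ solve $L\psi_i=0$ with $\psi_i|_M=h_i$, and set
\begin{equation}
\cU=\operatorname{span}\{\psi_1,\dots,\psi_k,\ \partial_{y_1}u,\dots,\partial_{y_{n+1-k}}u\}\subset\ker L.
\end{equation}
We write $|\psi|$ for the Euclidean norm of the coefficients of $\psi\in\cU$.

\begin{lemma}\label{lem_unstable}
The following holds for all sufficiently small $r$. For all $E\geq1$ and $\eps>0$, and all scales $s\leq s_1(E,\eps)$, every $\psi\in\cU$ satisfies \eqref{ratio}. Moreover, for every affine $\ell$ there is a $\psi\in\cU$ with $[\ell-\psi]_s\leq\eps[\ell]_s$. For each fixed $s$ and $E$, the quantity $[\psi]_s$ is comparable to $|\psi|$.
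\end{lemma}

\begin{proof}
First let $E=1$. The generators of $\cU$ are uniformly bounded on $B_{s_0}$. As $r\to0$ they converge locally uniformly on $B_{s_0}\cap\{y\neq0\}$ to smooth functions whose gradients at the origin form a basis of $\R^{n+1}$. So there is a fixed small scale at which, for all small $r$, every nonzero $\psi\in\cU$ satisfies \eqref{growth} with the constants of Corollary \ref{cor_three} for $\eps=\frac15$, and $[\psi]_s$ is comparable to $|\psi|$. Iterating the corollary gives \eqref{ratio}, with $\eps=\frac15$, at all smaller scales.

We can now apply the corollary with any $\eps$ at sufficiently small scales. Thus the distance of $\psi$ from the affine functions is $o([\psi]_s)$ as $s\to0$, uniformly in $\psi$ and $r$. This property passes from $E=1$ to every $E$, because $\rho\leq Cs$ on $B_s$ and all the norms are comparable on affine functions. It implies \eqref{ratio} and the last assertion. The approximation of affine functions follows because $\cU$ and the affine functions modulo constants both have dimension $n+1$.
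\end{proof}

Consequently, for all scales $s\leq s'$ and all $\eps>0$,
\begin{equation}\label{U_growth}
C_\eps^{-1}(s'/s)^{1-\eps}[\psi]_s\leq[\psi]_{s'}\leq C_\eps(s'/s)^{1+\eps}[\psi]_s\qquad(\psi\in\cU).
\end{equation}

For $d\in\{1,2\}$, let $\cA^d$ be the space of tame functions such that, for some $E$ and for all $j\geq0$ and $\eps>0$,
\begin{equation}
|\nabla^j\varphi|\leq C_{j,\eps}\,\rho^{-j}|x|^{d-\eps}\Big(\frac{|x|}{\rho}\Big)^E\quad\text{on }\Omega_0\cap B_{s_0}.
\end{equation}
Note that $\cA^2\subset\cA^1$, that $\nabla\cA^2\subset\cA^1$, and that $\nabla u\in\cA^1$. By \eqref{U_growth}, the sums $\R\oplus\cA^1$ and $\R\oplus\cU\oplus\cA^2$ are direct.

\begin{proposition}\label{prop_asymp}
Let $\varphi$ be tame. If $\rho^2L\varphi\in\cA^1$, then $\varphi\in\R\oplus\cA^1$. If $\rho^2L\varphi\in\cA^2$, then $\varphi\in\R\oplus\cU\oplus\cA^2$. The bounds on $B_{s_0}$ for the components depend only on those for $\varphi$ and $\rho^2L\varphi$.
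\end{proposition}

\begin{proof}
Let $d\in\{1,2\}$ and $d-1<\mu<\mu'<d$. Choose $E$, independent of $\mu$, such that $\|\varphi\|_{s_0}\leq C$ and $\|\rho^2L\varphi\|_s\leq Cs^\mu$. Put $\cU_1=\{0\}$, $\cU_2=\cU$, and
\begin{equation}
\Lambda(f,s)=\max_{s\leq s'\leq s_0}(s/s')^{\mu'}[f]_{s'}.
\end{equation}
We claim that there is a dyadic $\vartheta<1$ such that, for all small $s$ and all $f\in\varphi+\cU_d$, there is a $\psi\in\cU_d$ with
\begin{equation}\label{improve}
[\psi]_s\leq C\Lambda(f,s),\qquad\Lambda(f-\psi,\vartheta s)\leq\tfrac12\vartheta^\mu\Lambda(f,s)+C's^\mu.
\end{equation}
Let $\eps>0$ and write $\Lambda=\Lambda(f,s)$. If $\Lambda\geq C''s^\mu$, with $C''$ large depending on $\eps$, then Lemma \ref{lem_affine} applies with exponent $\mu'$. Together with Lemma \ref{lem_unstable}, it gives $\psi\in\cU_d$ with $[f-\psi]_s\leq\eps\Lambda$. For $\vartheta s\leq s'\leq s$ we get $[f-\psi]_{s'}\leq\vartheta^{-E}\eps\Lambda$. For $s'\geq s$ we get $[f-\psi]_{s'}\leq C(s'/s)^{\mu'}\Lambda$, by \eqref{U_growth}. Hence
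\begin{equation}
\Lambda(f-\psi,\vartheta s)\leq(C\vartheta^{\mu'}+\eps\vartheta^{-E})\Lambda,
\end{equation}
and we choose first $\vartheta$ and then $\eps$ small. If instead $\Lambda<C''s^\mu$, we take $\psi=0$. This proves the claim.

Iterate \eqref{improve} along the scales $s^{(j)}=\vartheta^js^{(0)}$. We obtain $\psi^{(j)}\in\cU_d$ such that $[\psi^{(j)}]_{s^{(j)}}$ and $[\varphi-\sum_{i<j}\psi^{(i)}]_{s^{(j)}}$ are both at most $C(s^{(j)})^\mu$. If $d=2$, then \eqref{U_growth} with $1+\eps<\mu$ shows that $\psi=\sum\psi^{(j)}$ converges, and that the tail starting at $j$ has size $O((s^{(j)})^\mu)$ at scale $s^{(j)}$.

In both cases we conclude that $[\varphi-\psi]_s\leq Cs^\mu$ for all $s$. Summing the differences of the optimal constants gives $\|\varphi-\psi-\bar\varphi\|_s\leq Cs^\mu$ for some $\bar\varphi\in\R$. By \eqref{U_growth}, $\psi$ and $\bar\varphi$ do not depend on $\mu$. The derivative bounds follow from Schauder estimates on the sets $Q_x$.
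\end{proof}

If $\varphi\in\R\oplus\cA^1$, we call its constant component the \emph{value} of $\varphi$.

\subsection{Formal solutions}\label{sec_formal}

Let $h(\lambda)$, $\lambda\in\R^D$, be a smooth family in $C^\infty(M)$ with $h(0)=0$. For $a\in\R^k$ and $\xi\in\R^{n+1}$, set
\begin{equation}
V(x;\xi,a,\lambda)=u\Big[h(\lambda)+\sum_{i=1}^ka_ih_i\Big](x+\xi).
\end{equation}
By Corollary \ref{cor_tame}, all Taylor coefficients of $V$ in $(\xi,a,\lambda)$ are tame. From now on $z\in\R^k$ denotes the axial component of the translation $\xi$, and $\omega=(z,\lambda)$.

\begin{proposition}\label{prop_formal}
There are unique formal power series $\gamma(\omega)$, $a(\omega)$ and $t(\omega)$ without constant terms, such that
\begin{equation}\label{formal_v}
\mathbf v:=V\big(\cdot\,;(z,\gamma(\omega)),a(\omega),\lambda\big)-t(\omega)=u+\sum_{\alpha\neq0}\omega^\alpha v_\alpha
\end{equation}
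has all its coefficients $v_\alpha$ in $\cA^2$.
\end{proposition}

\begin{proof}
We argue by induction on $|\alpha|$. We have
\begin{equation}\label{v_alpha}
v_\alpha=\varphi_\alpha+\gamma_\alpha\cdot\partial_yu+\sum_ia_{i,\alpha}\psi_i-t_\alpha,
\end{equation}
where $\varphi_\alpha$ is tame and is determined by the coefficients of lower order. Since $\cE(\mathbf v)=0$ formally, $L\varphi_\alpha=Lv_\alpha$ is a sum of terms
\begin{equation}
D^m\Pi^{ij}(\nabla u)[\nabla v_{\beta_1},\dots,\nabla v_{\beta_m}]\,\partial_{ij}v_{\beta_0}.
\end{equation}
Here $v_0=u$, the indices $\beta_1,\dots,\beta_m$ are nonzero, and all $|\beta_l|<|\alpha|$. Relative to the natural size of $u$, each $v_\beta$ contributes a factor of the form $|x|^{-\eps}(|x|/\rho)^E$. Hence $\rho^2L\varphi_\alpha\in\cA^2$. By Proposition \ref{prop_asymp}, exactly one choice of $\gamma_\alpha,a_\alpha,t_\alpha$ gives $v_\alpha\in\cA^2$.
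\end{proof}

Let $\Psi_i$ and $X_j$ be the formal series obtained from $\partial_{a_i}V$ and $\partial_{\lambda_j}V$ by the substitution in \eqref{formal_v}. They solve the linearization of $\cE$ at $\mathbf v$, and their coefficients are tame. If all lower coefficients lie in $\R\oplus\cA^1$, then $\rho^2L$ of the next one lies in $\cA^1$, since only derivatives of the lower ones enter. By Proposition \ref{prop_asymp} and induction, all coefficients lie in $\R\oplus\cA^1$. Taking values, we obtain formal power series $\zeta_i(\omega)$ and $\chi_j(\omega)$.

Now differentiate \eqref{formal_v} with respect to $\omega$:
\begin{equation}
d_\omega\mathbf v=\nabla_x\mathbf v\cdot d(z,\gamma)+\sum_i\Psi_i\,da_i+\sum_jX_j\,d\lambda_j-dt.
\end{equation}
All coefficients of $d_\omega\mathbf v$ and of $\nabla_x\mathbf v$ have value zero. So we get the first variation formula $dt=\sum\zeta_i\,da_i+\sum\chi_j\,d\lambda_j$. In other words, the series $W=t-\sum\zeta_ia_i$ satisfies
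\begin{equation}\label{dW}
dW=-\sum_ia_i\,d\zeta_i+\sum_j\chi_j\,d\lambda_j.
\end{equation}

At $\lambda=0$, the series $\gamma,a,t$ do not depend on the family $h(\lambda)$, and $X_j$ depends only on $\partial_jh(0)$, linearly. This defines a linear map
\begin{equation}
\cJ:C^\infty(M)\to\R[[z]],\qquad\chi_j(z,0)=\cJ(\partial_jh(0)),\qquad\zeta_i(z,0)=\cJ h_i.
\end{equation}
Each coefficient of $\cJ h$ is continuous in $h$, because each of the above bounds involves only finitely many derivatives of $h$.

\begin{lemma}\label{lem_versal}
Let $J\geq1$. If $r$ is small enough, then the matrix $\partial\zeta/\partial z(0)$ is invertible, and the $J$-jet of $\cJ h$ takes every value as $h$ ranges over $C^\infty(M)$.
\end{lemma}

\begin{proof}
It suffices to show that, for fixed $h\in C_c^\infty(\R^k)$, the series $\cJ h$ converges coefficientwise to the Taylor series of $\hat h(\cdot,0)$ as $r\to0$. Take $h(\lambda)=\lambda h$. By Corollary \ref{cor_tame} and Proposition \ref{prop_asymp}, all bounds on $B_{s_0}$ in the above construction are independent of $r$. So we can pass to subsequential limits on $B_{s_0}\cap\{y\neq0\}$.

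We first show that at $\lambda=0$ all coefficients of $\gamma,a,t$ tend to zero. Suppose that this holds below order $|\alpha|$. Then $\varphi_\alpha\to\partial_z^\alpha U_k/\alpha!=0$ in \eqref{v_alpha}. So the limit of $v_\alpha$ is a linear combination of $1$, the functions $\partial_{y_j}U_k$, and the functions $\hat h_i$. This combination is $O(|x|^{3/2})$ on the cone $\{|y|\geq|x|/2\}$. Hence it is trivial, which completes the induction.

It follows that the coefficient of $z^\alpha$ in $X_1$ converges to $\partial_z^\alpha\hat h/\alpha!$. On the same cone this coefficient differs from its value by $O(|x|^{1/2})$, uniformly in $r$. So its value converges to $\partial_z^\alpha\hat h(0,0)/\alpha!$.
\end{proof}

Fix such an $r$, and subtract from $\zeta$ its constant term. Then $(\zeta,\lambda)$ is a formal coordinate system, and in these coordinates \eqref{dW} reads
\begin{equation}\label{gradW}
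\partial_{\zeta_i}W=-a_i,\qquad\partial_{\lambda_j}W=\chi_j.
\end{equation}

\subsection{Conclusion of the argument}

We now prove Theorem \ref{thm_gen}. The normalized slices of the flows of $M^\lambda$ at time $-1$ are given by a smooth family $h(\lambda)$, so that $u_\lambda=u[h(\lambda)]$ from that time on. We take $\gamma$, $\zeta$ and $W$ from Section \ref{sec_formal}, with $r$ fixed. Denote Taylor polynomials of degree $K$ by a superscript $K$. For a point $\xi=(z,y)$, put
\begin{equation}
\eta=|\xi|+|\lambda|,\qquad P_K=(y-\gamma^K,-a^K),\qquad\kappa=|P_K(\xi,\lambda)|.
\end{equation}
We assume that $\kappa\geq\eta^{K/4}$, that $0<\eps<\frac14$, and that $\eta>0$ is small.

\smallskip
\emph{Step 1: An approximate flow.} For large $E_0$, the function
\begin{equation}
\Theta=|x|^{-1/(2K+2)}\Big(\frac{|x|}{\rho}\Big)^{E_0}
\end{equation}
satisfies $\Theta\geq c>0$ and $|\nabla^j\Theta|\leq C_j\rho^{-j}\Theta$. Moreover, on $\Omega_0$,
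\begin{equation}\label{v_bound}
|\nabla^jv_\alpha|\leq C_j\rho^{2-j}\Theta\qquad(1\leq|\alpha|\leq K).
\end{equation}
Extend the $v_\alpha$ to all of $\{u\geq-1,\ \rho>0\}$ so that \eqref{v_bound} still holds. To do so, apply Seeley's extension \cite{See} in balls $B(x,c\rho(x))$ centered on $\{u=0\}$, and use a partition of unity. Let $\phi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\begin{equation}
v=u+\phi(\eta^{1/2}\Theta)\sum_{1\leq|\alpha|\leq K}\omega^\alpha v_\alpha,\qquad\varphi=u_\lambda(\cdot+\xi)-t^K-v.
\end{equation}
We are then in case (N), with $\tau=\eta^{1/2}$.

We claim that $|F|\leq C(\eta^{1/2}\Theta)^{K+1}$ on $\Omega$. Where $\eta^{1/2}\Theta\geq1$, this is trivial. Elsewhere, expand $\cE(v)$ in $\omega$ to order $K$. The remainder is $O((\eta\Theta)^{K+1})$, and the coefficients vanish on $\Omega_0$. A point $x\in\Omega\setminus\Omega_0$ lies within distance $C\eta^{1/2}\rho(x)$ of $\Omega_0$. By Taylor's theorem in $x$, the coefficient of $\omega^\alpha$ at such a point is $O(\eta^{(K+1)/2}\Theta^{|\alpha|})$. This proves the claim. With $E=(K+1)E_0$, it gives
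\begin{equation}\label{error}
\rho^2|F|\leq C\eta^{K/2}|x|^{3/2}\Big(\frac{|x|}{\rho}\Big)^E,\qquad\text{where }\eta^{K/2}=o(\kappa).
\end{equation}

\smallskip
\emph{Step 2: The difference is an unstable solution.} On compact subsets of $\{-1<u<0\}$, smooth dependence on the parameters gives
\begin{equation}\label{leading}
\begin{aligned}
\varphi&=V(\cdot\,;\xi,0,\lambda)-V(\cdot\,;(z,\gamma^K),a^K,\lambda)+O(\eta^{K+1})\\
&=(y-\gamma^K)\cdot\partial_yu-\sum_ia_i^K\psi_i+o(\kappa).
\end{aligned}
\end{equation}
So along any sequence with $\eta\to0$, a subsequence of $\varphi/\kappa$ converges on these sets to some $\psi\in\cU$ with $|\psi|=1$.

We claim that $\Lambda:=\sup_\Omega|\varphi|\rho^E\leq C\kappa$. Note that $\Lambda\to0$ as $\eta\to0$. Suppose that $\Lambda/\kappa\to\infty$ along a sequence. By \eqref{error} and Proposition \ref{prop_damp}, there is a $\delta>0$ such that $|\varphi|\rho^E\leq\Lambda/2$ on $\{\rho\leq\delta\}$. On $\Omega\cap\{\rho\geq\delta\}$ the functions $\varphi/\Lambda$ are equicontinuous, by the interior estimate and \eqref{leading}. They tend to zero on compact subsets of $\{u<0\}$, hence uniformly on this set. This is a contradiction.

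Given the claim, the same two tools show that $[\varphi]_s/\kappa\to[\psi]_s$ for each fixed scale $s$.

\smallskip
\emph{Step 3: Following the difference down the scales.} Take $\delta$ and $l$ from Corollary \ref{cor_three}. By Lemma \ref{lem_unstable} and Step 2, we can fix a small scale $s_2$ at which the hypotheses of the corollary hold for all small $\eta$, and at which $[\varphi]_{s_2}$ is comparable to $\kappa$. Iterate the corollary as long as $[\varphi]_s\leq\delta s^2$. Along the iteration
\begin{equation}\label{kappa_growth}
c\,\kappa s^{1+\eps}\leq[\varphi]_s\leq C\kappa s^{1-\eps}.
\end{equation}
Together with \eqref{error}, the lower bound guarantees the condition on $F$ in \eqref{growth}. It also shows that the iteration stops, at a scale $s_*$ with $\delta s_*^2<[\varphi]_{s_*}\leq4\delta s_*^2$. By \eqref{kappa_growth} and \eqref{ratio},
\begin{equation}\label{s_star}
c\,\kappa^{1/(1-\eps)}\leq s_*\leq C\kappa^{1/(1+\eps)},\qquad[\varphi]_s\leq Cs_*^2(s/s_*)^{1+\eps}\quad(s_*\leq s\leq s_2).
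\end{equation}

\smallskip
\emph{Step 4: Reading off the curvature.} It remains to show that $|\nabla u_\lambda(\xi)|$ is comparable to $s_*$. Then \eqref{two_sided} follows from \eqref{s_star}, after renaming $\eps$.

The set $\Omega\cap B_{s_*}$ contains a ball of radius $cs_*$ on which $\rho\geq cs_*$. On this ball $\varphi$ has oscillation $O(s_*^2)$. The Hessian bounds for $\varphi$ and $v$ therefore give $|\nabla u_\lambda(\xi)|\leq Cs_*$.

Suppose that $|\nabla u_\lambda(\xi)|/s_*\to0$ along a sequence with $\eta\to0$, and rescale by $s_*$. Then $v$ converges to $U_k$. Up to constants, $u_\lambda(\cdot+\xi)$ subconverges to a model $U'$ with $\nabla U'(0)=0$. The convergence is locally uniform, so in the limit
\begin{equation}
[U'-U_k]_1\geq\delta,\qquad[U'-U_k]_{2^j}\leq C2^{j(1+\eps)}\quad(j\geq0).
\end{equation}
By Theorem \ref{thm_models}(2), the second inequality forces $U'-U_k$ to be constant. This contradicts the first inequality, and proves Theorem \ref{thm_gen}. \qed

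\section{Proof of Theorem \ref{thm_finite}}\label{sec_finite}

\subsection{The {\L}ojasiewicz inequality}

Let $x_0=0$ be a singular point at the first singular time, and write $P_K=P_K(\cdot,0)$. The function $\sigma\mapsto\min_{|x|=\sigma}|P_K(x)|$ is semialgebraic. For small $\sigma$ it is therefore comparable to $\sigma^{e_K}$ with $e_K$ rational, or it vanishes, in which case we set $e_K=\infty$. There are two cases.

Suppose first that $e_K<K/4$ for some $K$. Then \eqref{two_sided} holds in a full neighborhood of $0$, and $\min_{|x|=\sigma}|\nabla u|=\sigma^{e_K+o(1)}$.

Suppose instead that $e_K\geq K/4$ for all $K$. Note that $|P_K(0,y)|=|y|$. So every small sphere contains a point with $\sigma^{K/4}\leq|P_K|\leq C\sigma^{K/4}$, and at this point $|\nabla u|\leq\sigma^{K/5}$.

Thus the $\limsup$ in \eqref{def_order} is a limit. It is rational in the first case and infinite in the second.

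Assume now that the order is finite, and fix $P=P_K$ as in the first case. Its zero at the origin is isolated. By {\L}ojasiewicz's theorem \cite{Loj}, there is a $\beta>0$ such that the negative gradient line of $|P|^2$ starting at any $x$ near $0$ converges to $0$ and has length at most $C|P(x)|^\beta$. Along this line $|\nabla u|\leq C|P(x)|^{1-\eps}$. Hence
\begin{equation}
|u(x)-u(0)|\leq C|P(x)|^{1-\eps+\beta}\leq C|\nabla u(x)|^{(1-\eps+\beta)/(1+\eps)}.
\end{equation}
Choosing $\eps<\beta/2$ gives \eqref{loj}.

In the setting of Theorem \ref{thm_finite}, all critical points in $\{u\leq t_*\}$ are isolated. So there are only finitely many of them, say $x_1,\dots,x_l$, and for some $\delta>0$ there are no others in $\{u\leq t_*+2\delta\}$. Each singular time is the first singular time of the flow restarted slightly earlier. Therefore \eqref{loj} holds near each $x_i$, and
\begin{equation}\label{Hmax}
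\max_{M_t}H\leq C+C\sum_i|t-u(x_i)|^{-\theta}\qquad(t\leq t_*+2\delta).
\end{equation}

\subsection{Diameter control}

By \eqref{Hmax}, the gradient lines of $u$ in $\{u\leq t_*+2\delta\}$ have uniformly bounded length. We now project them to $M_t$. The idea of bounding a diameter by gradient lines goes back to D'Acunto-Kurdyka \cite{DK}.

Let $t\leq t_*+\delta$ be a regular time, which we may assume to be bounded away from $0$. For $x$ with $u(x)>t$, set $d(x)=\dist(x,M_t)$.

\begin{lemma}\label{lem_connect}
There are $\delta_1>0$ and $C<\infty$, independent of $t$, such that if $d(x)\leq\delta_1$, then any two points of $M_t\cap\bar B(x,2d(x))$ are joined in $M_t$ by a path of length at most $Cd(x)$.
\end{lemma}

\begin{proof}
Take counterexamples with $d(x_i)\to0$, and rescale by $d(x_i)$ around nearest points $p_i\in M_{t_i}$. If $\rho(p_i)/d(x_i)\to\infty$, then the slices converge smoothly to a hyperplane. Otherwise a subsequence of the arrival times converges to a model $U$ such that $\{U\geq0\}$ contains a unit ball. Then $0<\sup U$, so the slices converge smoothly to the connected hypersurface $\{U=0\}$. Either case gives a contradiction.
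\end{proof}

Decrease $\delta_1$ so that $\delta_1<\dist(M_{t_*+\delta},M_{t_*+2\delta})$, if these sets are nonempty. Given $p\in M_t$, follow the gradient line of $u$ from $p$ until it reaches either some $x_i$ or the set $\{d=\delta_1\}$. One of these happens before time $t_*+2\delta$.

Start very close to $p$, and subdivide the line into steps, where the step starting at $x$ has length $d(x)/2$ (the last one may be shorter). Points of $M_t$ nearest to the two ends of such a step lie in $\bar B(x,2d(x))$. By Lemma \ref{lem_connect} and the length bound, $p$ lies within bounded intrinsic distance of a point of $M_t$ nearest to the end of the line.

Choose a $\delta_1/2$-net in $\{d=\delta_1\}$ with boundedly many points. For each point of the net and each relevant $x_i$, choose a nearest point of $M_t$. By Lemma \ref{lem_connect} again, every $p\in M_t$ lies within bounded intrinsic distance of one of the chosen points. So $M_t$ is covered by boundedly many intrinsic balls of bounded radius. This bounds $\diam(M_t)$.

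\subsection{Curvature control}

We use a simple form of quantitative stratification, cf. \cite{CHN}. By Theorem \ref{thm_known}(2),(3) and compactness, for each $\vartheta>0$ there is a $\delta'>0$ such that, in any ball of small radius $s$, the set $\{\rho\leq\delta's\}$ lies within $\vartheta s$ of an $(n-1)$-plane. By iteration, for $s\leq C\sigma$ the set $\{\rho\leq s\}\cap B(x_i,\sigma)$ can be covered by $C_\eps(\sigma/s)^{n-1+\eps}$ balls of radius $s$. The area of $M_t$ in each of these is at most $Cs^n$.

For small $|x-x_i|$ we have $\rho\geq|x-x_i|^{m+\eps}$. Also $|A|\leq CH$. Summing over dyadic $\sigma$ and $s$, we get for $q\geq1$
\begin{equation}
\int_{M_t}|A|^q\,d\mu\leq C+C\sum_{\sigma\leq1}\ \sum_{s\geq c\sigma^{m+\eps}}\sigma^{n-1+\eps}s^{1-q-\eps}.
\end{equation}
For small $\eps$ the right hand side is finite if $m(q-1)<n-1$. This completes the proof of Theorem \ref{thm_finite}. \qed

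\section{Proof of Theorem \ref{thm_typical}}\label{sec_typical}

Set $J=(p+n)^{n-1}+1$. For a mean convex hypersurface with arrival time $u$ and for $i\in\mathbb N$, call a point $x$ \emph{$i$-flat} if $\bar B(x,1/i)\subset\mathcal K$ and
\begin{equation}
\min_{|x'-x|=\sigma}|\nabla u(x')|\leq\sigma^{2J}\qquad\text{for all }0<\sigma<1/i.
\end{equation}
This is a closed condition on the hypersurface and the point. At the first singular time the $\limsup$ in \eqref{def_order} is a limit. So every singular point at that time of order greater than $2J$ is $i$-flat for some $i$, and has $k\geq1$.

In the setting of Theorem \ref{thm_gen}, fix $r$ as in Lemma \ref{lem_versal}. Call the family $M^\lambda$ \emph{versal} at $x_0$ if the $J$-jets of the series $\chi_j(\cdot,0)$ span all $J$-jets.

\begin{proposition}\label{prop_cover}
Suppose that $k\geq1$ and that the family $M^\lambda$, $\lambda\in\R^D$, is versal at $x_0$. Then for each $i$ and all small $\eta$, the set
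\begin{equation}
\{(\lambda,x):\ |\lambda|+|x-x_0|\leq\eta,\ x\text{ is $i$-flat for }M^\lambda\}
\end{equation}
can be covered by $C\eta^{-(D-p-1)}$ balls of radius $\eta^2$.
\end{proposition}

\begin{proof}
Take $\Sigma$ and $\beta\leq1$ from Lemma \ref{lem_cluster}, with $c=p+n$. Fix an integer $N\geq3/\beta$, and put $\sigma=\eta^N$ and $K=4NJ$. We use the coordinates of Theorem \ref{thm_gen}, which changes only constants.

Let $(\lambda,x)$ belong to the set in question. There are points $\xi_l=(z_l,y_l)$, $l=1,\dots,J$, with $|\xi_l-x|=l\sigma$ and $|\nabla u_\lambda(\xi_l)|\leq C\sigma^{2J}$. By Theorem \ref{thm_gen} with $\eps=1$,
\begin{equation}
|P_K(\xi_l,\lambda)|\leq C\sigma^J+C\eta^{K/4}\leq C\sigma^J.
\end{equation}
In particular $y_l=\gamma^K(z_l,\lambda)+O(\sigma^J)$. So the points $w_l=\zeta^K(z_l,\lambda)$ have mutual distances comparable to $\sigma$. By \eqref{gradW}, they satisfy $|\partial_\zeta W^{K+1}(w_l,\lambda)|\leq C\sigma^J$.

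Let $G(w,\lambda)$ be the $J$-jet at $w$ of $W^{K+1}(\cdot,\lambda)$. Lemma \ref{lem_cluster} gives
\begin{equation}
\dist(G(w_1,\lambda),\Sigma)\leq C\sigma^\beta\leq C\eta^3.
\end{equation}
By \eqref{gradW} and versality, the polynomial map $G$ is a submersion near the origin. So $(w_1,\lambda)$ lies within $C\eta^3$ of $G^{-1}(\Sigma)$, which near the origin has dimension at most $k+D-(p+n)\leq D-p-1$. The point $x$ is determined by $(w_1,\lambda)$ up to $O(\sigma)$, through a fixed Lipschitz semialgebraic map.

Thus $(\lambda,x)$ lies within $C\eta^3$ of a fixed semialgebraic set of dimension at most $D-p-1$. The part of such a set in a ball of radius $C\eta$ can be covered by $C\eta^{-(D-p-1)}$ balls of radius $\eta^2/2$, see \cite{YC}. The assertion follows.
\end{proof}

Now let $\{M^b\}_{b\in B}$ be given. If $B$ has a boundary, extend the family slightly. Let $f_1,f_2,\dots$ be the monomials on $\R^{n+1}$. For $\mathbf c\in I=[-1,1]^{\mathbb N}$, let $M^{b,\mathbf c}$ be the normal graph of $\sum_j\eps_jc_jf_j$ over $M^b$. The numbers $\eps_j>0$ decay so fast that these perturbations are smooth and as small as we like. We show that almost every $\mathbf c$, with respect to the product measure, has the desired property.

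\smallskip
\emph{Versality.} Let $x$ be a singular point of the flow of $M^{b,\mathbf c}$ at its first singular time. The normal variations $\partial/\partial c_j$ span a dense subspace of $C^\infty(M^{b,\mathbf c})$. The flow is smooth up to the slice $M$ of Section \ref{sec_norm}.

The solution operator of the Jacobi equation from the initial time to $M$ has dense range in $C^\infty(M)$. Indeed, a distribution that annihilates the range generates a solution of the adjoint equation which vanishes at the initial time. This solution vanishes identically by backwards uniqueness \cite{LM}. The same duality argument is used in \cite{HV,SX,Sz1}.

By Lemma \ref{lem_versal} and the continuity of $\cJ$, there is therefore a $D$ such that the family with parameters $(b,c_1,\dots,c_D)$ is versal at $x$.

\smallskip
\emph{Dimension estimate.} Let $\mathcal B_i$ be the compact set of triples $(b,\mathbf c,x)$ such that $x$ is $i$-flat for $M^{b,\mathbf c}$. A \emph{$D$-slice} is a subset of $B\times I\times\R^{n+1}$ obtained by fixing all $c_j$ with $j>D$. Let $\mathcal G_{i,D,N}$ be the set of $e\in\mathcal B_i$ with the following property. For all $\eta\leq1/N$, the intersection of $\mathcal B_i$ with the closed $\eta$-ball around $e$ in its $D$-slice can be covered by $N\eta^{-(D-1)}$ open balls of radius $\eta^2$. This is a Borel set, because such covering numbers are upper semicontinuous in $e$, and up to changing $N$ it is enough to impose the condition for dyadic $\eta$. To be definite, we impose it only for those $\eta$.

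Apply Proposition \ref{prop_cover} to the versal family above, which has $p+D$ parameters. It shows that every triple in which $x$ is a first singular point of order greater than $2J$ lies in some $\mathcal G_{i,D,N}$.

Consider a subset of a $D$-slice of $\mathcal G_{i,D,N}$ of diameter at most $\eta$, where $\eta$ is small and dyadic. It is a union of at most $N\eta^{-(D-1)}$ sets of diameter at most $2\eta^2$. For small $\eta$ we have
\begin{equation}
N\eta^{-(D-1)}(2\eta^2)^D\leq\tfrac12\eta^D.
\end{equation}
Iterating this subdivision shows that each $D$-slice of $\mathcal G_{i,D,N}$ has zero $D$-dimensional Hausdorff measure. So its projection to the coordinates $(c_1,\dots,c_D)$ is a null set.

The projection of $\mathcal G_{i,D,N}$ to $I$ is an analytic set, hence measurable. By Fubini's theorem it is null. Taking the union over $i$, $D$ and $N$ proves Theorem \ref{thm_typical}. \qed

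\smallskip
Theorem \ref{thm_main} follows by applying Theorem \ref{thm_finite} with $t_*=T$ and $m=2J$, together with \eqref{Hmax} and $|A|\leq CH$.

\begin{appendix}

\section{Clusters of almost critical points}

The following lemma is a quantitative form of Tougeron's theorem \cite{Tou}. Let $\mathcal P_J$ denote the space of polynomials on $\R^k$ of degree at most $J$.

\begin{lemma}\label{lem_cluster}
Let $k,c\geq1$ and $J>c^k$ be integers. There are an algebraic set $\Sigma\subset\mathcal P_J$ of codimension at least $c$, and a $\beta\in(0,1]$, with the following property. Suppose that $\|f\|_{C^{J+1}(B_1)}\leq C_0$ and that $\sigma$ is small. Suppose that $w_1,\dots,w_J\in B_{C_0\sigma}$ have mutual distances at least $\sigma/C_0$, and that $|\nabla f(w_l)|\leq C_0\sigma^J$ for all $l$. Then the $J$-jet of $f$ at $0$ lies within $C\sigma^\beta$ of $\Sigma$, where $C=C(C_0,J,k)$.
\end{lemma}

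\begin{proof}
Identify $\mathcal P_{J-1}$ with the ring of polynomials modulo terms of degree at least $J$. Consider the linear map
\begin{equation}
T_f:(\mathcal P_{J-1})^k\to\mathcal P_{J-1},\qquad T_f(g)=\sum_ig_i\,\partial_if.
\end{equation}
It depends linearly on the $J$-jet of $f$. Let $\Sigma$ be the set of jets for which the cokernel of $T_f$ has dimension at least $J$. This is a cone, defined by the vanishing of certain minors.

Let $f$ be a nonzero complex linear combination of the polynomials $\sum_iz_i^j$, $2\leq j\leq c+1$, and let $j$ be the lowest degree that occurs. Then $\partial_if$ is a unit times $z_i^{j-1}$. So the cokernel has dimension at most $(j-1)^k<J$. Thus the complex cone defined by the same minors meets a $c$-dimensional subspace only at the origin. Its codimension is therefore at least $c$, and so is that of $\Sigma$.

Now let $f$ and the $w_l$ be as in the statement, and let $e:\mathcal P_{J-1}\to\R^J$ be evaluation at the $w_l$. By Taylor's theorem, $\|eT_f\|\leq C\sigma^J$. Lagrange interpolation by products of $J-1$ affine functions gives a right inverse $R$ of $e$ with $\|R\|\leq C\sigma^{1-J}$. The map $T_f-ReT_f$ takes values in $\ker e$, so its cokernel has dimension at least $J$. It differs from $T_f$ by $O(\sigma)$. Hence the minors defining $\Sigma$ are $O(\sigma)$ at $f$. The assertion follows from the {\L}ojasiewicz inequality for the distance to an algebraic set \cite{BCR}.
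\end{proof}

\end{appendix}

\begin{thebibliography}{99}

\bibitem{AAG} S. Altschuler, S. Angenent, and Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. \textbf{5} (1995).

\bibitem{AV} S. Angenent and J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. \textbf{482} (1997).

\bibitem{BK} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. \textbf{228} (2022).

\bibitem{BL} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{CHN} J. Cheeger, R. Haslhofer, and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. \textbf{23} (2013).

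\bibitem{CM_uniq} T. Colding and W. Minicozzi, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. \textbf{182} (2015).

\bibitem{CM_diff} T. Colding and W. Minicozzi, \emph{Differentiability of the arrival time}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem{CM_sing} T. Colding and W. Minicozzi, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. \textbf{204} (2016).

\bibitem{CM_reg} T. Colding and W. Minicozzi, \emph{Regularity of the level set flow}, Comm. Pure Appl. Math. \textbf{71} (2018).

\bibitem{CM_AT} T. Colding and W. Minicozzi, \emph{Arnold-Thom gradient conjecture for the arrival time}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{DK} D. D'Acunto and K. Kurdyka, \emph{Bounds for gradient trajectories and geodesic diameter of real algebraic sets}, Bull. London Math. Soc. \textbf{38} (2006).

\bibitem{DHS} J. Daniels-Holgate, O. Hershkovits, and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

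\bibitem{Du} W. Du, \emph{Bounded diameter under mean curvature flow}, arXiv:2004.03769.

\bibitem{DZ} W. Du and J. Zhu, \emph{Spectral quantization for ancient asymptotically cylindrical flows}, arXiv:2211.02595.

\bibitem{GH} P. Gianniotis and R. Haslhofer, \emph{Diameter and curvature control under mean curvature flow}, arXiv:1710.10347.

\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{Head} J. Head, \emph{On the mean curvature evolution of two-convex hypersurfaces}, J. Differential Geom. \textbf{94} (2013).

\bibitem{HV} M. Herrero and J. Vel\'azquez, \emph{Generic behaviour of one-dimensional blow up patterns}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{19} (1992).

\bibitem{HJ} Y. Huang and W. Jiang, \emph{The bounded diameter conjecture and sharp geometric estimates for mean curvature flow}, arXiv:2510.17060.

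\bibitem{HSY} B. Hunt, T. Sauer, and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. \textbf{8} (1960).

\bibitem{Loj} S. {\L}ojasiewicz, \emph{Sur les trajectoires du gradient d'une fonction analytique}, Seminari di Geometria 1982--1983, Univ. Bologna, 1984.

\bibitem{See} R. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. \textbf{15} (1964).

\bibitem{Sim} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. 1161, Springer, 1985.

\bibitem{S26} \emph{Structure of singular sets for mean convex mean curvature flows}, preprint, arXiv:2612.28123.

\bibitem{SWX} A. Sun, Z. Wang, and J. Xue, \emph{Passing through nondegenerate singularities in mean curvature flows}, arXiv:2501.16678.

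\bibitem{SWX2} A. Sun, Z. Wang, and J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.

\bibitem{SX} A. Sun and J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419, and its sequel, arXiv:2609.19390.

\bibitem{Sz1} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.

\bibitem{Sz2} G. Sz\'ekelyhidi, \emph{Mean convex flows with surgery}, arXiv:2606.00964.

\bibitem{Top} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. \textbf{83} (2008).

\bibitem{Tou} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem{Tsi} R. Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, preprint, 2026.

\bibitem{W1} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000).

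\bibitem{W2} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{W3} B. White, \emph{Subsequent singularities in mean-convex mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{54} (2015).

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
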